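\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\CI}{C_{\mathrm{I}}}
\newcommand{\Cfb}{C_{\mathrm{I}}^{\mathrm{fb}}}
\newcommand{\Cess}{C_{\mathrm{I}}^{\mathrm{ess}}}
\newcommand{\BSC}{\mathrm{BSC}}
\newcommand{\Level}{\textsc{Level}}

\begin{document}
\title{The Interactive Capacity of a Low-Noise Binary Symmetric Channel\\ is Exactly Half its Shannon Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the interactive capacity of the binary symmetric channel for every sufficiently small crossover probability $\eps>0$. In the standard model, where the order of speaking is arbitrary but fixed in advance, it is \emph{exactly} $\frac12(1-H(\eps))$.

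The upper bound holds at \emph{every} noise level and for every noisy binary-input channel, even with feedback and shared randomness. Thus the best rate of an interactive code tends to $1/2$, and not to $1$, as the noise vanishes. Haeupler [FOCS'14] conjectured a constant factor loss, and Efremenko, Kol, Paramonov, and Saxena [STOC'23] proved one for large alphabets. We obtain the binary case with the optimal constant.

The matching coding scheme is deterministic and also handles protocols whose order of speaking depends on the transcript. With feedback, a much simpler scheme shows that the interactive capacity is half the Shannon capacity for all noisy binary-input channels.
\end{abstract}

\section{Introduction}

How many uses of a noisy channel does it take to hold an $n$-bit conversation? If only one party talks, Shannon's answer is $n/C+o(n)$, where $C$ is the capacity of the channel. We show that a general conversation needs $2n/C-o(n)$ uses when the channel is allotted to the parties in advance. We also show that $2n/C+o(n)$ uses suffice for the binary symmetric channel $\BSC_\eps$ with small $\eps$, and for every noisy binary-input channel with feedback. To our knowledge, the interactive capacity was not previously known exactly for any noisy channel.

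\subsection{Prior Work}

\paragraph{From Constant Rate $\ldots$}
Schulman \cite{S92,S96} showed that every protocol can be simulated over $\BSC_\eps$ at a constant rate, and raised the question of how the best rate compares with $C=1-H(\eps)$. Kol and Raz \cite{KR} studied this rate when both the protocol and its simulation have a predetermined order of speaking. They proved the upper bound $1-\Omega(\sqrt{H(\eps)})$, which separates the two capacities for small $\eps$. For alternating protocols, and others with a short period, they achieved the rate $1-O(\sqrt{H(\eps)})$. Haeupler \cite{H14} achieved $1-O(\sqrt\eps)$ for alternating protocols. His scheme extends to all protocols in the richer model of \cite{GHS}, where each party decides on the fly when to transmit.

\paragraph{$\ldots$ to the Role of the Communication Order}
In the standard model, the known way to handle a general protocol is to make it alternating first, which can double its length. Haeupler \cite[Conjecture 1.1]{H14} conjectured that for irregular orders some constant factor loss is unavoidable, however small the noise. Efremenko, Kol, Paramonov, and Saxena \cite{EKPS} proved a variant for large alphabets: the rate is at most a universal constant below $1$. Their result does not cover binary protocols.

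\paragraph{Fixed Noise Levels}
Ben-Yishai, Kim, Ordentlich, and Shayevitz \cite{BKOS} achieved the rate $0.0302\,C$ over every binary memoryless symmetric channel. They allow protocols whose order depends on the transcript. For that larger class the upper bound $C/2$ is immediate, even without noise, since the first bit can decide who speaks from then on. They asked whether this bound is tight and suggested that it is not. A nontrivial upper bound for a fixed channel, away from the limit of small noise, is posed as an open problem in \cite{BKOshS}. The exact value for any discrete memoryless channel is posed as one in \cite{AM}.

\subsection{Our Results}

Let $\CI$ be the interactive capacity for protocols with a predetermined order, and $\Cfb$ the same quantity with noiseless feedback. Let $\Cess$ be the essential capacity of \cite{BKOS}, which requires deterministic simulations of all protocols. Section~\ref{sec:def} gives the definitions, from which $\Cess\le\CI\le\Cfb$.

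\begin{theorem}\label{thm:main}
There is an $\eps_0>0$ such that for every $0<\eps\le\eps_0$,
\[
\CI(\BSC_\eps)=\Cess(\BSC_\eps)=\frac{1-H(\eps)}{2}.
\]
\end{theorem}

\paragraph{A Rate Limit for All Noisy Channels}
Call a discrete memoryless channel \emph{noisy} if some output is possible under every input. A binary-input channel is noisy unless it transmits its bit perfectly.

\begin{theorem}\label{thm:converse}
Let $W$ be a noisy channel with Shannon capacity $C>0$, and let $0<\delta<1$. For all large $n$ there is an $n$-bit protocol with a predetermined order on which every simulation with at most $(2-\delta)n/C$ uses of $W$ succeeds with probability at most $\delta$, for uniformly random inputs. The simulation may use feedback and shared randomness, and its order may be tailored to that of the protocol.
\end{theorem}

A noiseless bit channel has $\CI=1$, so the capacity jumps from $1$ to $1/2$ at $\eps=0$. The theorem establishes the loss predicted by Haeupler for memoryless noise and a suitable random order. It also separates interactive from Shannon capacity for every $\eps\in(0,1/2)$.

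\paragraph{Optimal Coding Schemes}
With feedback the limit is attained at every noise level.

\begin{theorem}\label{thm:feedback}
Every noisy binary-input channel $W$ with Shannon capacity $C>0$ has $\Cfb(W)=C/2$.
\end{theorem}

Both of our schemes use the alternating order. The slots that this order would otherwise leave idle turn out to pay for the whole cost of interaction.

\subsection{Organization}
Section~\ref{sec:def} fixes the model. Section~\ref{sec:limit} proves Theorem~\ref{thm:converse}, and Section~\ref{sec:feedback} proves Theorem~\ref{thm:feedback}. Section~\ref{sec:problems} explains the difficulties that arise without feedback. Section~\ref{sec:scheme} gives the scheme for Theorem~\ref{thm:main}, and Section~\ref{sec:analysis} analyzes it. The three proofs are independent, and each has its own notation.

\section{Definitions and Preliminaries}\label{sec:def}

Logarithms are binary, and $x^+=\max(x,0)$.

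\subsection{Protocols and Channels}
An \emph{$n$-bit protocol} is a complete binary tree of depth $n$ in which each inner node is publicly assigned to Alice or to Bob. The input of a party consists of one bit for each node it owns. Following these bits from the root gives the \emph{transcript} $P\in\{0,1\}^n$. The protocol is \emph{non-adaptive}, or has a \emph{predetermined order}, if the owner of a node depends only on its depth.

A channel $W(z|x)$ is memoryless, has finite alphabets, and has Shannon capacity $C>0$. We write $\mathcal Z$ for its output alphabet. Let $Q^*$ be the output distribution under a capacity-achieving input distribution. Then $D(W(\cdot|x)\,\|\,Q^*)\le C$ for all $x$, with equality for every input of positive probability \cite[Theorem 4.5.1]{G68}.

\subsection{Simulations and Capacity}
A \emph{simulation} uses the channel $N$ times. The sender of each use is fixed in advance. It may depend on who owns which node, but not on the inputs or the noise. With \emph{feedback}, both parties see every output. The simulation succeeds if both parties output $P$.

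The capacity $\CI(W)$ is the supremum of all $\rho$ such that every non-adaptive $n$-bit protocol has a randomized simulation with $N\le n/\rho$ whose failure probability, maximized over protocols and inputs, tends to zero. Allowing feedback defines $\Cfb(W)$. Requiring deterministic simulations of all protocols, without feedback, defines $\Cess(W)$.

\subsection{A Remark on Randomness}
We describe our schemes with unlimited shared randomness. It can be removed by Newman's argument \cite{N91} and by drawing random bits from the channel noise, as in \cite{BKOS}.

\begin{lemma}\label{lem:derand}
Suppose that all $n$-bit protocols, or all non-adaptive ones, have alternating simulations over a noisy channel with shared randomness, length $cn+o(n)$, and failure probability $\exp(-n^{\Omega(1)})$. Then they have deterministic simulations of length $cn+o(n)$ and failure probability $o(1)$. The same holds with feedback.
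\end{lemma}
\begin{proof}
Simulate the protocol in chunks of depth $n_0=\lceil\sqrt n\rceil$. There are at most $4^{2^{n_0}}$ instances of this depth, counting owners and inputs. By Hoeffding's inequality and a union bound, there is a list of $2^{O(n_0)}$ values of the shared randomness such that a uniform choice from it fails on each instance with probability at most $1/n$. Bob repeatedly sends a symbol whose output is not deterministic. From the outputs Alice extracts $O(n_0)$ uniform bits by von Neumann's procedure, and she sends them back in an error correcting code. These bits select one list entry, which is used for all chunks. The instances along the true transcript do not depend on this entry, so a union bound over the chunks finishes the proof.
\end{proof}

\section{The $C/2$ Rate Limit}\label{sec:limit}

\subsection{Why a Fixed Order Loses Half}

Suppose the protocol has long turns of random lengths. A simulation advances only while the channel belongs to the party whose turn it is. For a schedule unrelated to the protocol, this is at most about half of the time. A schedule can be designed to fit a few alignments with the protocol, but not many at once.

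Noise forces many alignments. Consider the distribution of the position that the simulation has reached at each time. We show that each of several low quantiles of this distribution, viewed as a curve in time, must itself respect the schedule. Bursts of noise keep these curves apart. Hence the lowest curve is slow.

Viewing the order of a pointer jumping protocol as a subsequence of the schedule is the approach of \cite{EKPS}. The induction in Lemma~\ref{lem:window} follows the pointer jumping argument of Nisan and Wigderson \cite{NW}. The same factor two appears in list decoding of binary codes from insertions \cite{GHSh}.

\subsection{The Hard Communication Order}

Fix $\eta\le\delta/40$ with $1/\eta$ an integer, and set
\[
R=\eta^{-2},\qquad k=6R^2,\qquad m=k/\eta,\qquad T=\tau R,\qquad \phi=(\tfrac12+\eta)\tau .
\]
Here $\tau$ is a sufficiently large multiple of $2/\eta$. After $\tau$ we choose a sufficiently large constant $L$, and finally we let $\nu\to\infty$.

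Run a Markov chain on $\{A,B\}$ that changes its letter with probability $\eta$ in each step. Cut its first $\nu R$ letters into $\nu$ pieces of length $R$. Put an $A$ before and a $B$ after each piece, and call the resulting words \emph{frames}. The protocol has $L$ consecutive levels for each letter, owned by the party that the letter names. Thus $n=(R+2)L\nu$. Other lengths are obtained by adding $O(1)$ levels.

\begin{lemma}\label{lem:embed}
For every $w\in\{A,B\}^T$ and every initial distribution, the first $\phi R$ letters of the chain form a subsequence of $w$ with probability at most $e^{-\eta^2\tau/3}$.
\end{lemma}
\begin{proof}
Identify the letters with $\pm1$, and scan $w$ while matching greedily. Let $\mu$ be the mean of the first unmatched letter of the chain. The next letter $f$ of $w$ is matched with probability $a=(1+f\mu)/2$, and the new mean is $\mu'=\mu-2\eta fa$. Therefore
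\[
\frac{\mu'^2-\mu^2}{4\eta}=a\bigl(1-(2-\eta)a\bigr)\le\frac1{2-\eta}-a .
\]
Summing shows that, from any starting state, $R$ consecutive letters of $w$ give at most $\frac R{2-\eta}+\frac1{4\eta}\le(\frac12+\frac7{12}\eta)R$ matches in expectation. Apply the Azuma--Hoeffding inequality to the $\tau$ such pieces of $w$. The probability of $(\frac12+\eta)T$ matches is at most $\exp(-2(5\eta/12)^2\tau)$.
\end{proof}

Let $w_0,\dots,w_{M-1}$ be words of length at most $T$. A \emph{curve} is a nondecreasing map $y:\{0,\dots,M\}\to\{0,\dots,\nu\}$ with $y(M)-y(0)\le2\tau M$. It is \emph{fast at time $t$} if $y(t+1)\ge y(t)+\phi$ and the frames $y(t)+1,\dots,y(t)+\phi$ together form a subsequence of $w_t$. We then call these frames a \emph{fast segment} of $y$.

\begin{lemma}\label{lem:order}
For large $\nu$ the frames can be chosen so that the following holds for all $M\ge\sqrt\nu$ and all words $w_t$. If curves $y_1,\dots,y_m$ satisfy $y_{j+1}(t+1)\le y_j(t)$ for all $j<m$ and $t<M$, then there are at most $\eta M$ times at which $k$ or more of them are fast.
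\end{lemma}
\begin{proof}
Suppose there are more such times, and choose $k$ fast segments at each. Segments chosen at the same time are disjoint by hypothesis. The fast segments of a single curve are also disjoint, so any segment meets at most two of them. We can therefore greedily keep $s=\lceil\eta M/(2km)\rceil$ of the times so that all their $ks$ segments are disjoint.

Now fix the curves and the kept pairs $(j,t)$ before drawing the chain. There are at most
\[
(\nu+1)^m\binom{2\tau M+M}{M}^m2^{mM}\le(\nu+1)^m(18\tau)^{mM}
\]
choices. After padding to length $T$, there are $2^{Ts}$ choices for the words at the kept times. Expose the chain from left to right. By Lemma~\ref{lem:embed}, all $ks$ segments embed in their words with probability at most $e^{-ks\eta^2\tau/3}=e^{-2Ts}$. Hence a counterexample with this $M$ exists with probability at most $(\nu+1)^m(18\tau)^{mM}2^{-Ts}$. For large $\tau$ this is at most $(\nu+1)^m2^{-M}$, and the sum over $M\ge\sqrt\nu$ tends to zero.
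\end{proof}

We fix such frames from now on.

\subsection{The Position of a Simulation}

Let the inputs $X,Y$ be uniform, and fix a simulation with feedback. By averaging we may assume it is deterministic. Put $L'=\lfloor(1-\eta)L/C\rfloor$ and divide the channel uses into \emph{windows} of length $TL'$. For window $t$, form a word $w_t$ by writing $A$ whenever Alice completes another $L'$ uses within the window, and $B$ whenever Bob does. Then $|w_t|\le T$. Let $F_t(x)$ be the largest $x'\le\nu$ such that the frames $x+1,\dots,x'$ form a subsequence of $w_t$. The map $F_t$ is nondecreasing, and $x\le F_t(x)\le x+\tau$.

Choose an output $z_0$ and $\kappa>0$ with $W(z_0|x)\ge\kappa$ for all $x$. For the analysis, each party announces a \emph{flag} after each window. If all its uses in the window produced $z_0$, it raises the flag with probability $\prod\kappa/W(z_0|x)$, where the product runs over the symbols it sent. Otherwise it does not raise the flag.

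A \emph{history} consists of an initial segment of the outputs, flags of completed windows, and a prefix $v$ of $P$. Its probability given $(X,Y)$ is a function of $X$ times a function of $Y$. So $X$ and $Y$ are independent given any history.

The \emph{deficiency} of a random bit string is its length minus its entropy. Given a history, let $a$ and $b$ be the deficiencies of Alice's and Bob's input bits in the subtree at $v$, and let $Z=a+b$. The history is \emph{clean} if $Z\le1$. We use three standard facts.
\begin{enumerate}
\item[(D1)] Revealing outputs or flags that take at most $2^s$ values increases $\E Z$ by at most $s$.
\item[(D2)] Suppose we reveal the next bits $r$ of $P$, all owned by Alice, and that $r$ has deficiency $\Delta$. The new deficiencies satisfy $\E a'\le a-\Delta$ and $b'=b_r$, where $b_r\ge0$ and $\sum_rb_r\le b$. The symmetric statement holds for Bob.
\item[(D3)] A string of deficiency $\Delta$ lies in a given set of density at most $2^{-s}$ with probability at most $(\Delta+1)/s$.
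\end{enumerate}
The first part of (D2) is data processing and the chain rule. The second holds because $r$ is independent of $Y$ and deficiency is superadditive over disjoint subtrees.

After each window, reveal its outputs and flags. Then reveal $P$ one frame at a time until the history is clean. Let $\cH_t$ be the resulting history at the start of window $t$. The \emph{position} $x_t$ is the number of frames revealed in $\cH_t$, and $x_0=0$.

\begin{lemma}\label{lem:clean}
From any history that ends at a frame boundary, the expected number of frames revealed until it is clean is at most $2+4Z/L$.
\end{lemma}
\begin{proof}
Reveal one frame letter by letter. Its first $L$ bits $r$ are Alice's. Call a value \emph{likely} if its probability exceeds $2^{-L/2}$. By (D2) and (D3), $r$ is likely with probability at most $\frac2L(a-\E a'+1)$. Moreover $b-\E b'\ge\sum_r(1-\Pr[r])b_r$, so
\[
\E[b'\one_{r\text{ unlikely}}]\le2^{1-L/2}(b-\E b')\le\tfrac2L(b-\E b').
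\]
The symmetric bounds hold for the last letter, which is Bob's. Neither deficiency increases in expectation at any letter. If $Z'$ is the total deficiency after the frame, Markov's inequality gives
\[
\Pr[Z'>1]\le\tfrac2L(Z-\E Z')+\tfrac4L.
\]
Let $J$ be the number of frames revealed. Summing over these frames yields $\E J\le1+\frac2LZ+\frac4L\E J$, which implies the lemma for $L\ge8$.
\end{proof}

\begin{lemma}\label{lem:window}
Let $\lambda=\kappa^{TL'}$ and $\xi_t=(x_{t+1}-F_t(x_t))^+$. For every value of $\cH_t$,
\[
\Pr[x_{t+1}=x_t\mid\cH_t]\ge\lambda\qquad\text{and}\qquad\E[\xi_t\mid\cH_t]\le5 .
\]
\end{lemma}
\begin{proof}
Condition on $\cH_t$. Both flags are raised with probability exactly $\lambda$, whatever the inputs. In that case the posterior is unchanged, so it is still clean. This proves the first bound.

For the second, put $x^*=F_t(x_t)$. We may assume $x^*+2\le\nu$. Asymptotic notation in this proof refers to $L\to\infty$ and is uniform over histories, frames, and simulations.

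Split the letters after frame $x_t$ into maximal runs, and embed them greedily in $w_t$. Let run $g$ be the first that is not fully embedded. It lies in frame $x^*+1$, and $g\le T+1$. For $0<i<g$, let $s_i$ be the channel use at which the last letter of run $i$ is matched. Let $s_0$ be the start of the window and $s_g=s_{g+1}$ its end. If run $i$ has $e$ letters, then its owner has at most $eL'$ uses in $(s_{i-1},s_i]$. Let $\cG_i$ extend $\cH_t$ by the outputs up to $s_i$ and by $P$ up to the end of run $i$.

\emph{Claim: for each $i\le g+1$, with probability $1-o(1)$ the owner of run $i+1$ has deficiency at most $1$ under $\cG_i$.}

This holds for $i=0$. For the induction step, condition on a value of $\cG_{i-1}$ for which it holds. Say run $i$ is Alice's, and let $r\in\{0,1\}^{eL}$ be its part of $P$. Let $S$ be the set of values with probability above $2^{-eL+\eta L/4}$. By (D3), $\Pr[r\in S]=o(1)$. Let $z$ be the outputs in $(s_{i-1},s_i]$. Let $\mathcal L(z)$ be the set of at most $2^{\eta L/4}$ values whose probability given $z$ exceeds $2^{-\eta L/4}$.

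Compare with the experiment in which the outputs of Alice's uses are drawn independently from $Q^*$. There $z$ is independent of $r$, so $r\in\mathcal L(z)\setminus S$ has probability at most $2^{-eL+\eta L/2}$. In the true experiment, the log-likelihood ratio between the two is a sum of at most $eL'$ bounded terms, each with conditional mean at most $C$. It is therefore at most $(1-\eta)eL+\eta L/4$ with probability $1-o(1)$. It follows that
\[
\Pr[r\in\mathcal L(z)]\le o(1)+2^{-\eta eL+3\eta L/4}=o(1).
\]
Now average over $\cG_{i-1}$. By (D1) and (D2), the expected total deficiency just before $r$ is revealed is $O(L)$. So by (D2), Bob's deficiency $b'$ under $\cG_i$ satisfies $\E[b'\one_{r\notin\mathcal L(z)}]\le2^{-\eta L/4}O(L)$. Markov's inequality proves the claim.

Let $Z$ be the total deficiency under $\cG_{g+1}$. Let $\mathcal B$ be the event that the conclusion of the claim fails for $i=g$ or $i=g+1$, and let $\beta=o(1)$ be its probability. No outputs are added between $\cG_g$ and $\cG_{g+1}$, so (D2) gives $\E[Z\one_{\neg\mathcal B}]\le2$.

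To bound the contribution of $\mathcal B$, let $z$ now denote all outputs of the window, $r$ all $\ell$ newly revealed bits of $P$, and $u$ the input bits in the subtree below them. Since $\cH_t$ is clean, the density $f$ of $(r,u)$ relative to the uniform distribution has $\E\log f\le1$. Hence $\E(\log f)^+\le2$. The density of $u$ given $(z,r)$ is at most $f(r,u)2^{-\ell}/\Pr[z,r]$. Since $(z,r)$ determines $\mathcal B$, Jensen's inequality gives
\[
\E[Z\one_{\mathcal B}]\le2+\beta\log\bigl(|\mathcal Z|^{TL'}/\beta\bigr)=o(L).
\]

Thus $\E Z=o(L)$. This remains true after we reveal the two flags and $P$ up to the end of frame $x^*+2$. By Lemma~\ref{lem:clean}, a further $2+o(1)$ frames in expectation reach a clean history. The position $x_{t+1}$ is no later than that point, so $\E\xi_t\le4+o(1)$.
\end{proof}

\subsection{Noise Forces Many Alignments}

\begin{lemma}\label{lem:quantile}
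Let $\alpha=\frac12+4\eta$ and $\rho=\frac12(\lambda/2)^m$. For every stretch of $M\ge\sqrt\nu$ windows starting with window $s$,
\[
\Pr[x_{s+M}-x_s\le\alpha\tau M\mid\cH_s]\ge\rho .
\]
\end{lemma}
\begin{proof}
Condition on $\cH_s$ and renumber so that $s=0$. Let $Q_t(u)=\min\{x:\Pr[x_t\le x]\ge u\}$ be the quantile function of $x_t$. It is nondecreasing in both $t$ and $u$. The first bound of Lemma~\ref{lem:window} gives
\begin{equation}\label{eq:apart}
Q_{t+1}(\lambda u)\le Q_t(u).
\end{equation}

Let $Q'_t$ be the quantile function of $F_t(x_t)+\xi_t$, and put $e_t=Q'_t-F_t\circ Q_t$. Since $F_t$ is nondecreasing, $F_t\circ Q_t$ is the quantile function of $F_t(x_t)$. Therefore
\begin{equation}\label{eq:respect}
e_t(u)\ge0\qquad\text{and}\qquad Q_{t+1}(u)\le F_t(Q_t(u))+e_t(u).
\end{equation}
Using independent auxiliary randomness, write $x_t=Q_t(U)$ with $U$ uniform in $(0,1)$. Then $\E[\xi_t\mid U]\le5$. Among all events of probability $u$, a random variable has the smallest integral on its lowest values. Hence
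\[
\int_0^uQ'_t\le\E\bigl[(F_t(x_t)+\xi_t)\one_{U\le u}\bigr]\le\int_0^uF_t\circ Q_t+5u .
\]
So $\int_0^u\sum_{t<M}e_t\le5uM$ for every $u$. For $j=1,\dots,m$ we can thus choose
\[
u_j\in\bigl[\tfrac12(\lambda/2)^j,(\lambda/2)^j\bigr]\qquad\text{with}\qquad\sum_{t<M}e_t(u_j)\le10M .
\]

Put $y_j(t)=Q_t(u_j)$. By \eqref{eq:respect}, $y_j$ advances by at most $(\tau+10)M$ in total, so it is a curve. Since $u_{j+1}\le\lambda u_j$, \eqref{eq:apart} shows that Lemma~\ref{lem:order} applies. At time $t$, the curve $y_j$ advances by at most $\tau+e_t(u_j)$ if it is fast, and by at most $\phi+e_t(u_j)$ otherwise. Consequently
\[
\sum_{j}\bigl(y_j(M)-x_0\bigr)\le m\phi M+\tau(kM+\eta mM)+10mM\le m\alpha\tau M .
\]
The lowest curve therefore has $y_m(M)\le x_0+\alpha\tau M$. Finally, $\Pr[x_M\le y_m(M)]\ge u_m\ge\rho$.
\end{proof}

An energy increment argument turns the small constant $\rho$ into a probability close to one.

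\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Choose a constant integer $h$ with $3/\sqrt{\rho h}\le\eta^2$. Pad the simulation to $V=(2-\delta)n/(CTL')+O(1)$ windows, where $2^h$ divides $V$. For large $L$ and $\nu$ we have $V/2^h\ge\sqrt\nu$ and
\begin{equation}\label{eq:short}
(\alpha+2\eta)\tau V\le(1+12\eta)(1-\tfrac\delta2)(1+\eta)(1+2\eta)\nu+O(1)<\nu .
\end{equation}

For an interval $I$ of windows, let $S_I\in[0,1]$ be the average of $\min(x_{t+1}-x_t,\tau)/\tau$ over $t\in I$. Write $S$ for this average over all $V$ windows. Bisect the windows $h$ times. Each bisection raises the mean of $\E S_I^2$ by the mean of $\frac14\E(S_{I'}-S_{I''})^2$, where $I'$ and $I''$ are the earlier and later halves of $I$. So at some scale the mean of $\E(S_{I'}-S_{I''})^2$ is at most $4/h$. Applying Lemma~\ref{lem:quantile} to $I''$ gives
\[
\E(S_{I'}-S_{I''})^2\ge\rho\,\E\bigl((S_{I'}-\alpha)^+\bigr)^2 .
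\]
Also $(S_I-\alpha)^+\le(S_{I'}-\alpha)^++\frac12|S_{I'}-S_{I''}|$. Averaging over this scale, and using convexity and Cauchy--Schwarz, we get $\E(S-\alpha)^+\le3/\sqrt{\rho h}\le\eta^2$.

Now $x_V\le\tau VS+\sum_t\xi_t$ and $\E\sum_t\xi_t\le5V\le\eta^2\tau V$. By Markov's inequality and \eqref{eq:short}, $x_V<\nu$ with probability at least $1-2\eta$. In that case the next $L$ bits of $P$ are Alice's. Given $\cH_V$, they have deficiency at most $1$ and are independent of Bob's output. By (D3), Bob is right with probability at most $2/L$. The success probability is thus at most $2\eta+2/L\le\delta$.
\end{proof}

\section{A Simple Coding Scheme with Feedback}\label{sec:feedback}

\subsection{Overview}
In Horstein's one-way scheme \cite{Hor}, the sender repeatedly says on which side of the posterior median the message lies. In a conversation, neither party knows the transcript. We therefore choose a path that is a median for both parties at once. Each party reports the side on which its own input first leaves this path. One of the two reports is determined by the transcript, and so carries $C$ bits of information about it.

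\subsection{Algorithm}
Let the protocol be non-adaptive. Adding a shared random bit to the input bit at every node relabels the tree and preserves the order, so we may assume uniform inputs. Let $(\pi_0,\pi_1)$ be a capacity-achieving input distribution. Both entries are positive since $C>0$.

\begin{algo}[Coding scheme with feedback]\label{alg:fb}
Repeat Steps 1 and 2 for $\lceil n/C+n^{2/3}\rceil$ iterations, then perform Step 3.
\begin{enumerate}
\item From the outputs so far, compute a root-to-leaf path $g$ with the following property. For each party and each $x\in\{0,1\}$, the posterior probability that its input disagrees with $g$ at one of its nodes on $g$, and has value $x$ at the first such node, is at most $\pi_x$.
\item Each party sends its bit at its first disagreement with $g$. If there is none, it sends a random bit, biased so that the overall posterior probability of sending $x$ is $\pi_x$.
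\item Take the paths $g$ of all iterations as candidates. While more than one remains, choose a node that has between one and two thirds of them below it. Each party says whether its input agrees with the path to this node, repeating the answer $\lceil n^{1/3}\rceil$ times. Discard the candidates that the answers exclude.
\end{enumerate}
\end{algo}

Step 3 is a simple case of the tree intersection search used in \cite{GH}.

\subsection{Proof of Correctness}
\begin{proof}[Proof of Theorem~\ref{thm:feedback}]
We construct the path in Step 1 from the root. At a node of Alice, let $l_x\le\pi_x$ be the probability that she has already disagreed, first with value $x$. Let $c_x$ be the probability that she has not, and holds $x$ here. Then $(l_0+c_0)+(l_1+c_1)=\pi_0+\pi_1$, so $l_x+c_x\le\pi_x$ for some $x$. Continue along the edge $1-x$. Treat Bob's nodes in the same way.

The inputs are independent given the earlier outputs. So the two new outputs $z_A,z_B$ are independent, each with law $Q^*$. They remain independent if we also condition on $P$. With all probabilities conditioned on the earlier outputs, the logarithm of the posterior probability of the true transcript increases by
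\[
\log\frac{\Pr[z_A\mid P]}{Q^*(z_A)}+\log\frac{\Pr[z_B\mid P]}{Q^*(z_B)} .
\]
Given $P$, the mean of each term is a divergence and so is nonnegative. If $P\ne g$, the owner of the node where they split sends a bit determined by $P$, and the corresponding term has mean $C$.

The log-posterior starts at $-n$, never exceeds $0$, and has drift at least $C$ until $g=P$. Its increments $\Delta$ are bounded above and satisfy $\E2^{-\Delta}\le1$ conditionally. By the Chernoff bound for martingales, $P$ becomes a candidate except with probability $\exp(-n^{\Omega(1)})$. Step 3 then finds it with $o(n)$ channel uses and the same reliability. The total length is $2n/C+o(n)$, which matches Theorem~\ref{thm:converse}.
\end{proof}

\section{Problems and Solutions without Feedback}\label{sec:problems}

Let one time unit consist of a slot for Alice followed by a slot for Bob. We must advance by $C=1-H(\eps)$ bits per time unit. While one party speaks, the slots of the other are idle. The listener can use them to \emph{echo} what it received, compressed against what the speaker sent as in \cite{SW}. The only other resource is half a time unit per message, gained because a reply can start in the very next slot. All overheads must fit into this half unit, however long the message is. (Haeupler and Velingker \cite{HV} earlier obtained rate $1-O(H(\eps))$ for protocols with long messages.)

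\paragraph{Ending a Message}
Random hashing transmits at capacity, but wastes a constant number of bits when few candidates remain. We finish instead with a prefix code obtained by rounding the candidates' weights to powers of two. This wastes less than a quarter of a bit. The rounding loss involves the constant $0.086$ from Gallager's analysis of Huffman codes \cite{G78}.

\paragraph{Unreliable Echoes}
Long echoes are reliable but slow. Short ones fail with constant probability, so they cannot be used throughout a long message. We shorten them only when some candidate has become heavy. If that candidate is wrong, its presence lets the true message gain weight slightly faster than at rate $C$. This bonus pays for the risk.

\paragraph{Checking without Redundancy}
As in the rewinding schemes of \cite{S92,KR,H14}, failures are found by comparing hashes, and as in \cite{S92,KR} we do so at many scales. Here, however, the speaker has no room for check bits. Only the listener sends hashes, and a speaker who sees a mismatch objects by sending zeros in place of data. A check still causes a loss if it delays the end of a message. We make this rare by checking at random times.

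\section{The Coding Scheme without Feedback}\label{sec:scheme}

Let $W=\BSC_\eps$. Let $K$ be the power of two with $K^2\le\log(1/\eps)<4K^2$. We take $\eps_0$ so small that $K$ exceeds a sufficiently large absolute constant. For $a\ge0$ put
\[
r_a=2^aK,\qquad b_a=2^{13}r_a .
\]
Alice's slots are at integer times and Bob's at half-integer times.

Extend the protocol below depth $n$ by an endless alternating exchange of zeros, started by the party that did not send bit $n$. A \emph{message} at a node $v$ is a path from $v$ to the first node of the other party. The owner of $v$ is the \emph{speaker}, and its input selects the \emph{true message} $m^*$. The other party is the \emph{listener}.

Each party keeps its own version of a node $v$ and of \emph{weights} $p(m)\ge0$ on the messages at $v$, with $\sum_mp(m)\le1$. It acts as speaker or listener according to its own $v$. The weights $p(m)=2^{-|m|}$ are called \emph{fresh}. The parties start at the root with fresh weights, and the weights become fresh whenever $v$ is extended.

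\subsection{The Three Moves}
Every move uses new shared randomness.

\paragraph{Hash Move}
For a uniformly random function $h$ from strings to bits, the speaker sends $h(m^*)$. The \emph{update} for the received bit $z$ is
\[
p(m)\gets\frac{p(m)\,W(z|h(m))}{\max(Z,1/8)},\qquad\text{where }Z=\sum_mp(m)\,W(z|h(m)).
\]
It multiplies each weight by a factor in $[\eps,8]$.

\paragraph{Raw Move}
The speaker sends the first bit of $m^*$, and this bit is appended to $v$.

\paragraph{Coded Move}
Choose $k$ uniformly from $\{K/2+1,\dots,K\}$. Put $\theta(m)=\min(0.9\,p(m),0.1)$. Call $m$ \emph{heavy} if $\theta(m)\ge2^{-k}$, and \emph{light} otherwise. Round each heavy $\theta(m)$ randomly to an adjacent power of two $q(m)$ so that
\begin{equation}\label{eq:round}
\E q(m)=\theta(m)\qquad\text{and always}\qquad Q:=\sum_{m\text{ heavy}}q(m)<\sum_{m\text{ heavy}}\theta(m)+0.1\le1 .
\end{equation}
This is standard dependent rounding. While two values are unrounded, shift mass between them, in a random direction and with mean zero, until one of them reaches a power of two. Round the last value on its own, which changes it by less than $0.1$.

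By Kraft's inequality, the heavy messages can be given prefix-free codewords of lengths $\log(1/q(m))\le k$. This leaves $2^k(1-Q)\ge1$ free words of length $k$. Each light message gets an independent uniformly random free word. The speaker sends the word of $m^*$. If the word belongs to a heavy message, that message is appended to $v$. Otherwise, let $Z$ be the total weight of the messages with this word. Their weights are divided by $\max(Z,2^{-k-2})$, and all other weights become zero.

\medskip
In raw and coded moves, the speaker acts on the bits it sent and the listener on the bits it received.

\subsection{Rounds and Checks}

The updates of hash moves are applied with a delay. The hash moves still waiting for their updates form the \emph{pending block}. The \emph{key} of a party consists of $v$, $p$, and the time slots of the pending block. Its \emph{state} consists of the key and its own copy of the pending bits, as sent or as received.

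A Hamming ball of radius $2^{a+1}=2r_a/K$ in dimension at most $2r_a$ has at most $2^{r_a/10}$ elements. A greedy choice therefore gives a map $E_a$ from words of length at most $2r_a$ to $\{0,1\}^{r_a/2}$ with the following property: distinct words of equal length at distance at most $2^{a+1}$ have images at distance more than $2^{a+1}$.

\paragraph{Round of Level $a$}
A round lasts $r_a$ time units, and the speaker makes $r_a$ hash moves. Let $g$ be a new shared random function from keys to $\{0,1\}^{r_a/2}$. The listener sends $E_a(z)\oplus g(\text{its key})$, where $z$ is its copy of the old pending block, followed by $r_a/2$ zeros.

The speaker looks for a word $z'$ within distance $2^a$ of its own copy such that $E_a(z')\oplus g(\text{its key})$ is within distance $2^a$ of the echo it received. If there are several, it takes the first. If there is none, it \emph{complains} and takes its own copy as $z'$. The speaker then applies the updates for $z'$, and the listener those for $z$. The moves of this round become the pending block.

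\paragraph{Check of Level $a$}
A check consists of $2^{11}$ \emph{test rounds} followed by $2^{11}$ \emph{verdict rounds}, all of level $a$. It lasts $b_a/2$ time units. A speaker who complains in a test round \emph{rejects}, and sends zeros in place of the hash bits in the verdict rounds. A listener \emph{rejects} if in every verdict round the last $r_a/2$ bits it receives contain at most $2^a$ ones.

\subsection{Algorithm}

Choose $J$ with $n^{1/4}\le r_J<2n^{1/4}$, and put $T=b_J\lceil n^{1/4}\rceil$. The simulation is a sequence of \emph{epochs}, each of which is one call of $\Level(J)$. Time is measured from the start of the epoch.

Shared randomness determines the \emph{bells} of an epoch. For each $a<J$ and each multiple $t\in(0,T)$ of $b_a$, a bell of level $a$ rings at time $t$ independently with probability $b_a^{-4}$. If several ring together, only the highest is kept. A bell of level $J$ rings at time $T$.

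\begin{algo}[$\Level(a)$, run by each party on its own state]\label{alg:level}\mbox{}
\begin{enumerate}
\item Save the state. The \emph{bell of this call} is the first one of level at least $a$ strictly after the present time. Let $t$ be its time.
\item If $a\ge1$: perform an \emph{opening} round of level $a$. Then, while the time is less than $t$, do the following. If $\max_mp(m)\ge2^{-10r_a}$, call $\Level(a-1)$. Otherwise perform an \emph{ordinary} round of level $a$.
\item If $a=0$ (the \emph{direct phase}): apply the pending updates, using one's own copy. While the speaker's next slot is before $t$, make a raw move if $p$ is fresh and a coded move otherwise. Fill the speaker's remaining slots before $t+K$ with hash moves, which form the new pending block. The listener sends zeros throughout.
\item Perform \emph{closing} rounds of level $a$ until time $t+b_a$. Those in the last $b_a/2$ time units form a check.
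\item On rejection, restore the saved state.
\end{enumerate}
\end{algo}

The parties run whole epochs until $n/C+n^{0.9}$ time units have passed. Each then outputs the first $n$ bits of its $v$.

The following timing facts hold whatever the parties receive. Rounds of level $a$ start at multiples of $r_a$, and find a pending block of length at most $2r_a$. The children of a call with bell $t$ end by time $t+b_{a-1}=t+b_a/2$. So if both parties enter $\Level(a)$ at the same time, they also perform its check at the same time. Finally, a bell at time $t$ affects no move or round that begins before $t$.

\section{Analysis and Proof of Correctness}\label{sec:analysis}

\begin{theorem}\label{thm:scheme}
For $0<\eps\le\eps_0$, the scheme simulates every $n$-bit protocol with $2n/C+o(n)$ alternating uses of $\BSC_\eps$ and failure probability $\exp(-n^{\Omega(1)})$.
\end{theorem}

\paragraph{Proof Outline}
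Fix the inputs. We show that a move raises a potential at a rate slightly above $C$, unless it is a hash move made when the message is nearly complete. We then bound the cost of such moves and of all failures. One surplus term pays for the former, and a second pays for the latter. Constants in $O(\cdot)$ are absolute until the final proof.

\paragraph{Potential}
Suppose the keys agree. Then $v$ is a prefix of the true transcript, because each party's own bits in its $v$ are correct. Let $\bar p$ be the weights that the listener would have after applying the updates for all hash moves so far. Put $d=-\log\bar p(m^*)$ and
\[
\Phi=|v|+|m^*|-d+\psi(d)-5\cdot\one[\bar p\text{ is not fresh and }d<4],\qquad\psi(d)=\frac{K}{100(K+d)} .
\]
For fresh weights, $|v|+|m^*|-d=|v|$. The function $\psi$ is convex and decreasing, with values in $[0,0.01]$.

The \emph{gain} of a period is the increase of $\Phi$ minus $C$ times its duration. The duration of a move is the time from its first slot to the first slot of the next move. This is the number of bits sent, less $1/2$ if the move completes a message. We evaluate a hash move with the bit actually received, and a raw or coded move as if no bit were flipped. A hash move is \emph{late} if it starts with $d<K$.

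\paragraph{Proofs}

\begin{lemma}\label{lem:moves}
Let $\sigma(d)=(K+d)^{-2}$. Given the past, a raw move from fresh weights and a coded move from other weights have expected gain at least $\sigma(d)$. A hash move has expected gain at least
\[
\sigma(d)+\tfrac14\max_m\bar p(m)^2-9\cdot\one[\text{the move is late}].
\]
\end{lemma}
\begin{proof}
Write $p$ for $\bar p$, and $d'$ for the new value of $d$.

\emph{Hash move.} Put $y=2Z\in[0,2]$. Then $d-d'=\log(2W(z|h(m^*)))-\log\max(y,\frac14)$, and the first term has mean $C$. Given $z$ and $h(m^*)$, the factors $2W(z|h(m))$ for $m\ne m^*$ are independent, with mean $1$ and variance $(1-2\eps)^2$. Hence
\[
\E y\le1+2^{-d}\qquad\text{and}\qquad\E(1-y)^2\ge(1-2\eps)^2\sum_{m\ne m^*}p(m)^2.
\]
On $[0,2]$ we have $-\ln\max(y,\frac14)\ge(1-y)+\frac14(1-y)^2$. Therefore
\[
\E[d-d']\ge C-3\cdot2^{-d}+\tfrac14\max_mp(m)^2 .
\]
This proves the bound for late moves. If $d\ge K$, the indicator in $\Phi$ stays zero and $\E d'\le d-\frac12$. By Jensen's inequality, $\psi$ increases in expectation by at least $\frac K{200}\sigma(d)\ge\sigma(d)+3\cdot2^{-d}$.

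\emph{Raw move.} If the message is completed, the gain is at least $0.49$. Otherwise it is at least $\psi(d-1)-\psi(d)\ge\sigma(d)$.

\emph{Coded move.} If $d<4$, then $m^*$ is heavy and its codeword has at most $5$ bits. The indicator in $\Phi$ vanishes after the move, so the gain is at least $0.49$. Now let $d\ge4$, so that $\theta(m^*)=0.9\cdot2^{-d}$, and condition on $k$.

Suppose $m^*$ is heavy. Since $\log(1+x)-x<0.087$ on $[0,1]$, its codeword has expected length at most $d+\log\frac{10}9+0.087<d+\frac14$. The expected gain is at least $d-0.01-(d+\frac14-\frac12)=0.24$.

Suppose $m^*$ is light. Then $u=d-k>-0.16$. Let $s<1$ be the total weight of the heavy messages. By \eqref{eq:round}, $\E Q\le0.9s$ and $1-Q>0.9(1-s)$. So
\[
\E\frac1{1-Q}=1+\E\frac Q{1-Q}\le\frac1{1-s},\qquad\text{and hence}\qquad\E[2^kZ]\le2^{-u}+1 .
\]
We have $d'=u+\log\max(2^kZ,\frac14)\ge u-2$. As $\ln\max(y,\frac14)\le y-1$ for all $y\ge0$, we get $\E d'\le u+2^{1-u}\le d-K/4$. By Jensen's inequality, the expected gain is at least
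\[
\tfrac{K^2}{400}\sigma(d)-2^{1-u}-5\cdot\one[u<6].
\]

The first of these terms is also a lower bound in the heavy case. Averaged over $k$, the two subtracted terms contribute $O(2^{-(d-K)^+}/K)$. For large $K$ this is at most half of the first term, which proves the lemma.
\end{proof}

A round of level $a$ is \emph{faulty} if at least $r_a/(2K)=2^{a-1}$ of its bits are flipped. A direct phase is faulty if any of its bits is flipped. The parties are \emph{synchronized} if their keys agree and the pending block is empty or comes from a round or direct phase that was not faulty.

A check \emph{works} if all of the following hold:
\begin{itemize}
\item none of its rounds is faulty;
\item either both parties reject, or neither rejects and they end synchronized;
\item if they were synchronized at its start, neither rejects.
\end{itemize}

\begin{lemma}\label{lem:check}
A round or direct phase that starts synchronized and is not faulty ends synchronized and causes no complaint, provided the speaker has not rejected. Given the past and all bells, a round of level $a$ is faulty with probability at most $2^{-500r_a}$. A check of level $a$ that both parties perform together fails to work with probability at most $2^{-500r_a}$, whatever their states.
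\end{lemma}
\begin{proof}
In such a round, the pending block and the echo each have fewer than $2^a$ flips. By the choice of $E_a$, the speaker finds exactly the listener's copy. A direct phase inherits its pending block from a round of level $0$ or $1$. Such a round has no flips unless it is faulty. This proves the first statement.

Write $r=r_a$. A round is faulty with probability at most $2^{2r}\eps^{r/(2K)}\le2^{(2-K/2)r}$.

If the keys differ at the start of a round, a speaker's mask $g(\text{its key})$ is independent of everything it receives in that round. It then avoids complaining with probability at most $2^{r/10}2^{r/10}2^{-r/2}\le2^{-r/4}$. A listener who is sent hash bits in the verdict rounds receives independent uniform bits, and so rejects with probability at most $(2^{-r/4})^{2^{11}}$.

Now consider a check with no faulty round. Suppose the keys differ at the start of every test round after the first. Except with probability $2\cdot2^{-511r}$, every party that acts as a speaker rejects. Every party that acts as a listener then rejects too, because the other party, in either role, sends zeros in the second half of each verdict round.

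Otherwise the parties are synchronized at the start of some test round, and there is one speaker and one listener. If the speaker rejects, so does the listener. If not, they stay synchronized, and the listener rejects with probability at most $2^{-512r}$. A speaker never complains if the check started synchronized. Adding the probabilities proves the lemma.
\end{proof}

Consider an epoch that starts synchronized. Its call of $\Level(J)$ is \emph{joint}, and so is every call made by a joint call that is not yet spoiled. A joint call becomes \emph{spoiled} at the first of the following moments: the end of a faulty round of its own, a flip in its own direct phase, or the end of a check that does not work and belongs to it or to one of its children.

By Lemma~\ref{lem:check} and induction, the parties enter each joint call together and synchronized. They leave it synchronized if its check works. For the analysis, if the check of $\Level(J)$ does not work, we let both parties restore the state saved at the start of the epoch.

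A move is \emph{counted} if no running joint call is spoiled when it begins. The rest of the epoch consists of \emph{gaps}. A gap starts after a counted move. It ends together with a spoiled call, namely the innermost enclosing joint call whose check works, or else the call of $\Level(J)$. We measure the gain of a gap from the outcome assigned to the preceding move. The gains of the counted moves and the gaps then add up to the gain of the epoch, up to $O(1)$.

\begin{lemma}\label{lem:gap}
A gap that ends together with a call of duration $\Delta$ has gain at least $-O(K^2\Delta)$. The gain of an epoch is $O(K^2T)$ in absolute value.
\end{lemma}
\begin{proof}
Take any moment in a joint call, including its end, at which the keys agree. Consider Alice's operations since the start of the call that no restoration has undone. At the chosen moment $v$ is correct. Also $m^*$ has positive weight, because a speaker never gives its true message weight zero.

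Both properties must have held throughout these operations. Indeed, a wrong $v$ stays wrong, and once $m^*$ has weight zero, $v$ can only be extended by a wrong message. Hence each hash update changes $|v|+|m^*|+\log p(m^*)$ by at most $\log(1/\eps)<4K^2$. Each raw or coded move of $\ell$ bits changes it by at most $\ell+2$. At both ends, only $O(\Delta)$ updates are outstanding. So $\Phi$ is within $O(K^2\Delta)$ of its value at the start of the call.

Apply this just before the last counted move and at the end of the gap. That move itself changes $\Phi$ by $O(K^2)$. Applying it to $\Level(J)$ gives the second statement.
\end{proof}

\begin{lemma}\label{lem:late}
Every counted late move is of one of the following kinds.
\begin{enumerate}
\item[(i)] It lies in the first $2r_J$ or the last $b_J$ time units of the epoch.
\item[(ii)] It lies in $[t,t+2b_j)$ for a bell of level $j<J$ at time $t$, and the first move that begins at or after $t$ is counted and has $d\le7b_j$.
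\item[(iii)] It lies in $[t,t+2b_j)$ for a bell of level $j<J$ at time $t$ that is the bell of a spoiled call.
\end{enumerate}
\end{lemma}
\begin{proof}
An ordinary round of level $a$ starts with $\max p<2^{-10r_a}$ and at most $r_a$ pending updates. Any opening rounds that directly follow it have total length less than $r_a$. Throughout these rounds,
\[
\bar p(m^*)\le2^{-10r_a}8^{3r_a}\le2^{-K},
\]
so none of their moves is late.

Every other maximal chain of opening rounds either starts the epoch or directly follows the end of a call. If that call has level $i$, the chain lasts less than $2r_i$. All remaining hash moves lie between the bell of a call and the end of that call.

So a late move not of kind (i) lies in $[t,t+2b_j)$ for a bell of level $j<J$ at time $t$. Between $t$ and this move, the parties only finish calls with bell $t$ and then perform opening rounds. If one of the calls with bell $t$ is spoiled, we are in case (iii). Otherwise all moves begun in this period are counted hash moves, and no restoration occurs. Each of them lowers $d$ by at most $3$. The first therefore has $d\le K+6b_j\le7b_j$.
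\end{proof}

\begin{lemma}\label{lem:epoch}
An epoch that starts synchronized has expected gain at least $-O(b_J)$.
\end{lemma}
\begin{proof}
Let $S$ be the sum of $\sigma(d)$ over the counted moves. Let $B$ be the sum of $\frac14\max\bar p^2$ over the counted hash moves. By Lemma~\ref{lem:moves}, the counted moves gain at least $\E S+\E B$ in expectation, less $9$ for each late one. Late moves of kind (i) cost $O(b_J)$.

\emph{The term $S$ pays for kind (ii).} Fix a multiple $t\in(0,T)$ of $b_0$, and consider the first move that begins at or after $t$. Whether it is counted, and if so its value of $d$, are independent of the bells at time $t$. Given that it is counted and given $d$, the expected cost of kind (ii) due to $t$ is at most
\[
\sum_{j:\,7b_j\ge d}18b_j\cdot b_j^{-4}=O\bigl((K+d)^{-3}\bigr)\le\sigma(d).
\]
A move lasts at most $K<b_0$, so different times $t$ give different moves. The total expected cost is thus at most $\E S$.

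\emph{The term $B$ pays for kind (iii) and the gaps.} Consider a joint call of level $a$ and duration $\Delta$. It has at most $\Delta$ rounds, at most $\Delta$ children, and one check. A direct phase has at most $2\Delta$ slots, each flipped with probability $\eps\le2^{-K^2}$. By Lemma~\ref{lem:check}, given the past and all bells, the call becomes spoiled with probability at most $4\Delta\,2^{-250r_a}$. For $a=J$, the resulting expected loss is $o(1)$.

Let $a<J$. If the call is spoiled, charge it the sum of three amounts: the bound $O(K^2\Delta)$ of Lemma~\ref{lem:gap}, the amount $18b_j$ if its bell has level $j<J$, and one extra unit. Without the extra units, these charges cover all remaining gaps and all late moves of kind (iii).

Condition on the past at the start $s$ of the call, but not on later bells. The waiting time for its bell is dominated by a geometric one, so $\E\Delta^2=O(b_a^{10})$. Also
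\[
\E[\Delta\,b_j\one_{j<J}]\le\sum_{t>s}(t-s+b_a)\Pr[\text{its bell is at time}\ge t]\sum_{i\ge a}b_i^{-3}\le\E\Delta^2 .
\]
The expected charge is therefore at most $O(K^2b_a^{10})\,2^{-250r_a}\le\frac14\,2^{-40r_a}$.

The call was made because $\max p\ge2^{-10r_{a+1}}=2^{-20r_a}$. If it directly follows a spoiled call, the extra unit of that call covers its expected charge. Otherwise its pending block is the round just finished, whose moves were counted, and $p$ is the value of $\bar p$ before the first move of that round. This move contributes at least $\frac14\,2^{-40r_a}$ to $B$. No move and no extra unit is used twice. Hence the expected charges, without the extra units, total at most $\E B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Regard $\eps$ as a constant. There are $O(\sqrt n)$ epochs. With our convention for the check of $\Level(J)$, each starts synchronized. By Lemma~\ref{lem:check}, the convention alters the execution with probability only $\exp(-n^{\Omega(1)})$.

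By Lemmas~\ref{lem:gap} and~\ref{lem:epoch}, each epoch has gain $O(\sqrt n)$ in absolute value and conditional expected gain at least $-O(n^{1/4})$. By Azuma's inequality, the total gain is at least $-n^{0.8}$, except with probability $\exp(-n^{\Omega(1)})$. At least $n/C+n^{0.9}$ time units have passed, so at the end $\Phi>n+1$ and hence $|v|+|m^*|>n$. No message crosses depth $n$, so $|v|\ge n$ and both parties output the transcript. Each time unit consists of two channel uses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:scheme} and Lemma~\ref{lem:derand} give $\Cess\ge C/2$. Theorem~\ref{thm:converse} gives $\CI\le C/2$, and $\Cess\le\CI$ by definition.
\end{proof}

We close with three comments on the scope of these results.
\begin{itemize}
\item The success probability in Theorem~\ref{thm:converse} can be made arbitrarily small. By Markov's inequality and truncation, the limit $C/2$ therefore also holds when the length of a simulation is measured in expectation, as in \cite{KR}.
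\item Our $\eps_0$ is very small, and our schemes are not computationally efficient. We do not know whether $\CI(\BSC_\eps)=\frac12(1-H(\eps))$ for all $0<\eps<1/2$. By Theorem~\ref{thm:feedback}, any better upper bound would have to use the absence of feedback.
\item Haeupler's conjecture also predicts a constant factor loss from a single random error. Our proof needs a constant noise rate and does not address that version.
\end{itemize}

\end{document}
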